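\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\def\ga{\gamma}
\def\la{\lambda}
\def\de{\delta}
\def\eps{\varepsilon}
\def\Y{\mathbf{Y}}
\def\C{\mathbb{C}}
\def\RR{\mathbb{R}}
\def\HH{\mathcal{H}}
\def\EE{\mathcal{E}}
\def\Tr{\mathrm{Tr}}
\def\Wr{\mathrm{Wr}}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\pf{\noindent{\bf Proof.} }
\def\epf{\hfill\rule{6.5pt}{6.5pt}\medskip}

\begin{document}

\title{Ground states and central charges of spin chains\\ associated with braided Yangians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
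In \cite{GSS} the quantum elementary symmetric polynomials in the braided Yangian of an involutive or Hecke symmetry $R$ were shown to commute.
The first of them gives the Hamiltonian of a closed spin chain. For any $R$ of bi-rank $(m|0)$ and $q=e^{i\ga}$, $0\le\ga<\pi/m$, we prove that the ground state
energy in the vacuum sector of this chain is given by real Bethe roots and that its finite-size correction contains the central charge of the algebra $W_m$.
We also find eigenvalues corresponding to weights from the Kac table. As an application, we prove Sutherland's formula for the $SU(m)$ antiferromagnet,
the value $c=m-1$ for this model, and the values of $c$ predicted for the $SU(m)$ anyon chains.
\end{abstract}

{\bf AMS Mathematics Subject Classification, 2020:} 81R50, 82B23, 20C08

\section{Introduction}

Fix a finite dimensional complex vector space $V$ and an operator $R\in{\rm End}(V^{\otimes 2})$ such that
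$$
R_1R_2R_1=R_2R_1R_2,\qquad (R-q)(R+q^{-1})=0 .
$$
Here $R_k$ is the operator $R$ applied to the factors $k$ and $k+1$ of a tensor power of $V$. For $q=1$ one speaks of an {\it involutive symmetry}, the flip $P$ being
the simplest example. Otherwise $R$ is a {\it Hecke symmetry}, and $q$ is then supposed not to be a root of unity. Our symmetries are skew-invertible and have bi-rank
$(m|0)$, $m\ge2$ (see \cite{GPS}). So there is a matrix $C$ with $\Tr_{(2)}R_{12}C_2=I$ and $\Tr\,C=q^{-1}+q^{-3}+\dots+q^{1-2m}$. It defines the $R$-trace $\Tr_RX=\Tr\,CX$.

The {\it braided Yangian} $\Y(R)$ of \cite{GS} is generated by a matrix series $L(u)=I+O(u^{-1})$ with the relation
\be
R_1(u,v)L_1(u)L_{\overline 2}(v)=L_1(v)L_{\overline 2}(u)R_1(u,v),\qquad L_{\overline 2}=R_1L_1R_1^{-1}.
\label{yang}
\ee
In it $R(u,v)=R-(q-q^{-1})u/(u-v)$ for a Hecke symmetry and $R(u,v)=R-1/(u-v)$ for an involutive one. Gurevich, Saponov and Slinkin \cite{GSS} proved that the quantum
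elementary symmetric polynomials $e_1(u)=\Tr_RL(u),e_2(u),\dots,e_m(u)$ commute. Thus, every representation of $\Y(R)$ gives an integrable model.
The basic one is the closed chain with the space of states $V^{\otimes n}$ and the antiferromagnetic Hamiltonian
\be
\HH=\sum_{k=1}^n(R_k-q),\qquad{\rm where}\quad R_n:=G^{-1}R_{n-1}G,\quad G=R_{n-1}\dots R_2R_1 .
\label{ham}
\ee
For $R=P$ it is the periodic $SU(m)$ chain of Sutherland \cite{Su}, which for $m=2$ is the Heisenberg chain.

The purpose of commuting families is to solve such models for large $n$. Let
$$
q=e^{i\ga},\qquad 0\le\ga<\pi/m,\qquad h=\ga/\pi,
$$
and set
\be
\begin{gathered}
\EE=-\frac{\sin\ga}{\ga}\int_{-\infty}^{\infty}
\frac{\sinh\frac{(1-h)\omega}{2h}\,\sinh\frac{(m-1)\omega}{2}}{\sinh\frac{\omega}{2h}\,\sinh\frac{m\omega}{2}}\,d\omega,\\
v_F=\frac{2\pi\sin\ga}{m\ga},\qquad c=(m-1)\Big(1-\frac{m(m+1)h^2}{1-h}\Big).
\end{gathered}
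\label{const}
\ee
At $\ga=0$ all our formulae are understood as limits. For $n$ divisible by $m$ the ground state energy has long been expected to be
\be
E_n=n\,\EE-\frac{\pi v_F\,c}{6n}+o(1/n).
\label{main}
\ee
According to \cite{BCN, A}, the coefficient $c$ in such an expansion is the central charge of the continuum limit. The value (\ref{const}) is the central charge of the
algebra $W_m$ \cite{FL}.

\begin{remark}\rm
The leading term of (\ref{main}) goes back to Bethe and Hulth\'en for the Heisenberg chain and to \cite{Su, BVV} in higher rank. The second term was computed in \cite{dV} for
vertex models, in \cite{BR} for face models, and by Karowski and Zapletal \cite{KZ} for the closed chain (\ref{ham}). These computations assume that the ground state
corresponds to a particular real solution of the Bethe equations and that the roots are regularly distributed for large $n$.

For $m=2$ the leading term has been established rigorously, see \cite{YY, DS, K, DKKMT}. Kozlowski \cite{K} also proved finite-size expansions at non-zero magnetization,
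where the roots stay in a bounded interval. In the ground state they spread over the whole line. As far as we know, the second term of (\ref{main}) has been proved only in cases
which are trivial or reduce to free fermions, and for the $SU(m)$ chain with $m\ge3$ even the first term has remained without proof.
\end{remark}

In the present paper we prove (\ref{main}) for all $m$, all $0\le\ga<\pi/m$ and all $R$ (Theorem \ref{th:main}). In general $\HH$ is not self-adjoint, and $E_n$ means its
eigenvalue with the least real part in the vacuum sector, which corresponds to the rectangular Young diagram with $m$ rows. For an involutive $R$ this is the least
eigenvalue on the whole space $V^{\otimes n}$. In other sectors we exhibit eigenvalues whose $1/n$ terms are given by the Kac table of $W_m$. We work in the Hecke algebra,
so that roots of unity are covered as well.

The proof rests on three observations. First, $-\HH$ has non-negative entries in the Kazhdan--Lusztig basis of the vacuum sector. So the ground state can be followed in $\ga$,
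in the spirit of Yang and Yang \cite{YY}. Second, at $\ga=\pi/(m+1)$ both $E_n$ and the energy of a real solution of the Bethe equations can be computed exactly.
The special role of this point is known from \cite{St, DZ}. Third, each level of the nested Bethe equations is a rank one system with a monotone source. This gives a bound,
uniform in $n$, for the irregularity of the roots.

The next section relates the spectrum of $e_1(u)$ to Wronskians. In section 3 we construct real solutions of the Bethe equations and identify the ground state.
Their energy is computed in section 4. Section 5 is devoted to the Sutherland and anyon chains.

\section{Closed chains via quantum symmetric polynomials}

We use the notation
$$
\de=2\cos\ga,\qquad U_k=q-R_k,\qquad s(x)=\frac{\sinh\ga x}{\ga},\qquad \check R_k(x)=s(x+i)-s(x)U_k .
$$
Then $U_k^2=\de U_k$. The operator $\check R(x)/s(x)$ equals $R(u,v)$ with $u/v=e^{-2\ga x}$ or, in the involutive case, with $u-v=ix$.

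Given numbers $z_1,\dots,z_n$, $n\ge2$, put $\varphi(x)=\prod_ks(x-z_k)$ and consider the following operators in $V^{\otimes(n+1)}$, where $R_n$ has its usual meaning:
$$
B=R_n\dots R_2R_1,\qquad T(x)=\check R_1(x-z_1)\check R_2(x-z_2)\dots\check R_n(x-z_n).
$$
We regard $L=BT(x)/\varphi(x)$ as a matrix in the last factor with entries in ${\rm End}(V^{\otimes n})$. It gives a representation of $\Y(R)$. Indeed, let a prime
denote the shift of all positions by one. The braid relation gives $BB'R_1=R_{n+1}BB'$ and
$$
BT(x)\,R_{n+1}\,BT(y)=R_{n+1}BB'\,T'(x)T(y),
$$
while the Yang--Baxter equation gives $\check R_1(x-y)T'(x)T(y)=T'(y)T(x)\check R_{n+1}(x-y)$. Together these identities imply (\ref{yang}). By \cite{GSS} the operators
$$
\tau(x)=q^{2m-1}\,\Tr_{R(n+1)}BT(x),
$$
which are proportional to the images of $e_1(u)$, commute for different $x$.

Let $H_n(q)$ be the Hecke algebra with the generators $R_1,\dots,R_{n-1}$. Since $H_{n+1}=H_n\oplus H_nR_nH_n$, the properties of $C$ show that $\tau(x)$ is the image of an
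element of $H_n(q)$ which depends on $R$ only through $q$ and $m$. This element makes sense for every $q$. Denote by $S^\la$ the Specht module of a partition $\la$ of $n$,
with $R_k=q$ in $S^{(n)}$. The module $V^{\otimes n}$ is a direct sum of modules $S^\la$ with at most $m$ rows, and each of them occurs \cite{GPS}.

So from now on we fix $\la=(\la_1,\dots,\la_m)$ and study $\tau(x)$ and $\HH$ in $S^\la$. Roots of unity are no longer excluded. The operators $\tau(x)$ in $S^\la$ still
commute, by continuity. Their joint eigenvalues depend only on the composition factors of the module. They are symmetric in $z_1,\dots,z_n$, since conjugation by
$\check R_k(z_k-z_{k+1})$ interchanges $z_k$ and $z_{k+1}$.

We have $\Tr_{R(n+1)}B=G$ and $BR_n=R_{n-1}B$. Hence, for $z_1=\dots=z_n=0$,
\be
\tau(x)=q^{2m-1}s(x+i)^n\,G\,\Big(1+\frac{x}{s(i)}\,\HH+O(x^2)\Big).
\label{expand}
\ee

To describe the eigenvalues we need Wronskians. Put $f^\pm(x)=f(x\pm i/2)$ and
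$$
\Wr(f_1,\dots,f_k)=\det\Big(f_a\big(x+i\tfrac{k+1}{2}-ij\big)\Big)_{a,j=1}^k .
$$
For $m$ functions $f_a$ let $\Wr^*$ be the same determinant with $j=0,2,3,\dots,m$ in place of $j=1,\dots,m$. The ratio $\Lambda_f=\Wr^*/\Wr$ depends only on the span of the $f_a$.

We recall the nested Bethe ansatz \cite{BVV, KR} in its Wronskian form. It concerns the standard symmetry in $V=\C^m$:
$$
R(v_a\otimes v_b)=
\begin{cases}
v_b\otimes v_a, & a<b,\\
q\,v_a\otimes v_a, & a=b,\\
v_b\otimes v_a+(q-q^{-1})\,v_a\otimes v_b, & a>b.
\end{cases}
$$
Write $T(x)(\zeta\otimes v_b)=\sum_av_a\otimes T_{ab}(x)\zeta$ for $\zeta\in V^{\otimes n}$. Then $t_\kappa(x)=\sum_a\kappa_aT_{aa}(x)$ is the usual transfer matrix with the twist $\kappa$.
Let $V[\la]\subset V^{\otimes n}$ be the subspace of weight $\la$, and let $d_a=\la_a+m-a$. Part 1 of the next statement is contained in \cite{MTV}, and part 2 in \cite{RTV}.

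\begin{proposition}\label{known}
{\rm 1.} Let $\ga=0$ and $\kappa_a=1$. Let $f_a$ be polynomials of degrees $d_a$ and let $z_k$ be the roots of their Wronskian. Then $\varphi\Lambda_f$ is an eigenvalue of $t_\kappa(x)$
in the space of highest vectors of weight $\la$.

{\rm 2.} Let $f_a=e^{\vartheta_ax}\prod_{j=1}^{\la_a}s(x-w_{aj})$ with generic $\ga$, $\vartheta_a$, $w_{aj}$. Define the $z_k$ by
$\Wr(f_1,\dots,f_m)={\rm const}\cdot e^{(\vartheta_1+\dots+\vartheta_m)x}\varphi(x)$, and put $\kappa_a=e^{i\vartheta_a}$. Then $\varphi\Lambda_f$ is an eigenvalue of $t_\kappa(x)$ in $V[\la]$.
\end{proposition}

We need a version for the $R$-trace which is free of genericity assumptions. It is convenient to use the variable
$$
\xi=\xi(x)=\frac{e^{2\ga x}-1}{2\ga},\qquad\qquad \xi(x)-\xi(y)=e^{\ga(x+y)}s(x-y).
$$

\begin{lemma}\label{lem:eig}
Let $0\le\ga<\pi/m$. Let $f_a$ be polynomials in $\xi$ of degrees $d_a$ such that $\Wr(f_1,\dots,f_m)$ is a non-zero multiple of
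$e^{m(m-1)\ga x}\prod_{k=1}^n(\xi-\xi(z_k))$. Then $\varphi\Lambda_f$ is an eigenvalue of $\tau(x)$ in $S^\la$.
\end{lemma}

\pf Take the standard symmetry and assume first that $\ga$ is small, so that $H_n(q)$ is semisimple. By Young's rule $V[\la]=S^\la\oplus S'$, where $S'$ is a sum of
modules $S^{\la'}$ with $\la'$ strictly dominating $\la$. This decomposition is continuous in $\ga$. The explicit form of $R$ shows that for $\zeta$ of weight $\la'$
$$
B(v_a\otimes\zeta)=q^{\la'_a}\,\zeta\otimes v_a+\sum_{b<a}F_{ab}\zeta\otimes v_b ,
$$
where $F_{ab}$ replaces one $v_b$ by $v_a$ in the weight. The operators $F_{ab}$ commute with $H_n(q)$, because $BR_{k+1}=R_kB$. So their images meet $V[\la]$ inside $S'$.
Here $C={\rm diag}(q^{1-2a})$. Consequently, for $\kappa_a=q^{\la_a+2(m-a)}$ the difference $\tau(x)-t_\kappa(x)$ maps $V[\la]$ to $S'$. Hence $t_\kappa(x)$ preserves $S'$, and
\be
{\det}_{V[\la]}\big(t_\kappa/\varphi-\Lambda_f\big)={\det}_{S^\la}\big(\tau/\varphi-\Lambda_f\big)\cdot{\det}_{S'}\big(t_\kappa/\varphi-\Lambda_f\big).
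\label{dets}
\ee

For $\ga=0$ we have $\tau=t_\kappa$, and the lemma is part 1 of Proposition \ref{known}. In this case the coefficient of $x^{n-2}$ in $\tau(x)$ is a scalar minus $\sum_{j<k}P_{jk}$.
The latter sum acts in $S^{\la'}$ as the sum of contents of $\la'$, which is strictly monotone with respect to dominance. Therefore $\varphi\Lambda_f$ is not an eigenvalue in $S'$.
So the last factor in (\ref{dets}) is not identically zero in $x$. This remains true for small $\ga$ and nearby coefficients of the polynomials $f_a$.

Let $\ga\ne0$. For generic $f_a$ their span has a basis whose $a$-th element is $e^{2(m-a)\ga x}$ times a polynomial of degree $\la_a$ in $e^{2\ga x}$. This is the form required
in part 2 of Proposition \ref{known}, with $\vartheta_a=\ga(\la_a+2(m-a))$. By continuity in the parameters, the left hand side of (\ref{dets}) vanishes.
Thus, the determinant over $S^\la$ vanishes on an open set of parameters. Being symmetric in the $z_k$, it is a rational function of $q$, $e^{2\ga x}$ and the coefficients of
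the $f_a$ as polynomials in $e^{2\ga x}$. So it vanishes whenever the Wronskian has the stated form. As the operators $\tau(x)$ commute, $\varphi\Lambda_f$ is one of their
joint eigenvalues. \epf

\section{Real Bethe roots and the ground state}

In this section $z_1=\dots=z_n=0$. We put
$$
M_a=\la_{a+1}+\dots+\la_m\quad(0\le a\le m),\qquad \nu_a=\la_a-\la_{a+1}\quad(1\le a<m),
$$
so that $M_{a-1}+M_{a+1}-2M_a=\nu_a$. We fix integers $0\le\mu_a\le\nu_a$ and assume that
\be
0\le\ga<\frac{\pi}{\la_1-\la_m+m}\,.
\label{range}
\ee
For $r=1,2$ consider the positive even functions
$$
k_r(x)=\frac{h\sin r\ga}{\cosh2\ga x-\cos r\ga}\le\frac{r}{2\pi x^2}
$$
and their primitives $\Theta_r(x)=\int_{-\infty}^xk_r$. One has $\Theta_r(+\infty)=1-rh$. With real numbers $x_{aj}$, $1\le a<m$, $1\le j\le M_a$, supplemented by
$x_{01}=\dots=x_{0n}=0$, we associate the counting functions
$$
Z_a(x)=\sum_{b=a\pm1}\sum_{j=1}^{M_b}\Theta_1(x-x_{bj})-\sum_{j=1}^{M_a}\Theta_2(x-x_{aj})-h .
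$$

\begin{definition}\rm
A {\em regular solution} is a collection of real numbers $x_{a1}<\dots<x_{aM_a}$, $1\le a<m$, satisfying the Bethe equations
\be
Z_a(x_{aj})=j-\tfrac12+\mu_a .
\label{bethe}
\ee
Its {\em energy} is the number
\be
E=-\frac{2\pi\sin\ga}{\ga}\sum_{j=1}^{M_1}k_1(x_{1j}).
\label{energy}
\ee
\end{definition}

The following constants will appear repeatedly:
\be
\begin{aligned}
X_a^-&=Z_a(-\infty)-\mu_a=-h-\mu_a,\\
X_a^+&=Z_a(+\infty)-M_a-\mu_a=(1-h)\nu_a-h-\mu_a .
\end{aligned}
\label{limits}
\ee

\begin{lemma}\label{lem:exist}
Let $\ga_0$ satisfy {\rm(\ref{range})}. There is a connected set of pairs $(\ga,\ \mbox{regular solution})$ whose projection is the whole segment $0\le\ga\le\ga_0$.
\end{lemma}

\pf Let $\Omega$ be the closed convex cone of vectors ${\bf x}=(x_{aj})$ with $x_{a1}\le\dots\le x_{aM_a}$. Let $\Phi({\bf x})$ be the vector with the components
$\Phi_{aj}=Z_a(x_{aj})-j+\frac12-\mu_a$. We claim that $\langle\Phi({\bf x}),{\bf x}\rangle>0$ for all large ${\bf x}\in\Omega$, uniformly in $\ga\le\ga_0$.

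Replace $\Theta_r(y)$ by $(1-rh)(1+{\rm sgn}\,y)/2$, and call the resulting vector $\Phi^0$. The error is an odd function of $y$ bounded by ${\rm const}/|y|$. In the scalar product
with ${\bf x}$ the errors combine in pairs, so
$$
\langle\Phi,{\bf x}\rangle=O(1)+\int_0^\infty\Big(\sum_{x_{aj}>t}\Phi^0_{aj}-\sum_{x_{aj}<-t}\Phi^0_{aj}\Big)\,dt .
$$
Suppose that exactly $p_a$ roots of level $a$ exceed $t$, and put $p_0=p_m=0$. Counting the pairs of roots we find that the first sum equals
\be
\sum_ap_aX_a^++\frac{1-h}{2}\sum_{a=1}^m\beta_a^2,\qquad\beta_a=p_a-p_{a-1}.
\label{first}
\ee
The $\beta_a$ are integers with zero sum, whence
$$
\sum_ap_a(\nu_a+1)=\sum_a\beta_ad_a\le\frac{d_1-d_m}{2}\sum_a\beta_a^2 .
$$
Since $X_a^+\ge-h(\nu_a+1)$, the expression (\ref{first}) is at least $1-h(\la_1-\la_m+m)>0$ unless all $p_a$ vanish. Similarly, the second sum, taken with its minus sign, is
(\ref{first}) with $-X_a^-\ge0$ in place of $X^+_a$, where now $p_a$ counts the roots below $-t$. It obeys the same bound. So $\langle\Phi,{\bf x}\rangle$ grows at least linearly
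in $\max|x_{aj}|$, and the claim follows.

Let $\Omega'$ be the intersection of $\Omega$ with a large ball centered at $0$. Consider the self-map of $\Omega'$ which sends ${\bf x}$ to the point of $\Omega'$ nearest to
${\bf x}-\Phi({\bf x})$. It is jointly continuous in $\ga$ and ${\bf x}$. By Browder's theorem \cite{B}, for such a family of self-maps of a compact convex set, the set of fixed
points has a connected component projecting onto the segment of parameters.

A fixed point satisfies $\langle\Phi({\bf x}),{\bf y}-{\bf x}\rangle\ge0$ for all ${\bf y}\in\Omega'$. Taking ${\bf y}=0$ we see that ${\bf x}$ is inside the ball. Suppose that
$x_{aj}=\dots=x_{aj'}$, $j<j'$, is a maximal group of equal roots. Moving $x_{aj}$ to the left and $x_{aj'}$ to the right we get $\Phi_{aj'}-\Phi_{aj}\ge0$, whereas this
difference equals $j-j'<0$. So ${\bf x}$ is an interior point of $\Omega'$, and $\Phi({\bf x})=0$. \epf

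The proof of the next lemma adapts a construction of Mukhin and Varchenko \cite{MV}.

\begin{lemma}\label{lem:wr}
The energy of any regular solution is an eigenvalue of $\HH$ in $S^\la$. If $\ga=\pi/(m+1)$, it equals $-n\de$.
\end{lemma}

\pf Put
$$
y_a(x)=e^{(m-a)(m-a-1)\ga x}\prod_{j=1}^{M_a}\big(\xi(x)-\xi(x_{aj})\big),\qquad 0\le a\le m .
$$
Comparing logarithmic derivatives and limits at $-\infty$, we see that for real $x,y$
\be
\frac{\xi(x+ir/2)-\xi(y)}{\xi(x-ir/2)-\xi(y)}=e^{-2\pi i\,\Theta_r(x-y)} .
\label{phase}
\ee
Hence $e^{2\pi iZ_a}=y_a^{++}y_{a-1}^-y_{a+1}^-/(y_a^{--}y_{a-1}^+y_{a+1}^+)$, and no factor here vanishes on the real line. So (\ref{bethe}) implies that
\be
\frac{(y_{a+1}g)^+}{y_a^{++}}+\frac{(y_{a+1}g)^-}{y_a^{--}}=0\qquad{\rm at\ all\ points}\quad x=x_{aj}
\label{res}
\ee
for $g=y_{a-1}$. The same then holds for any $g$ such that $\Wr(y_{a-1},g)$ vanishes at these points.

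Fix $b$, $1\le b\le m$, and put $g_{b-1,b}=y_{b-1}$. We are going to solve successively the equations
\be
\Wr(y_a,g_{a,b})=y_{a+1}\,g_{a-1,b},\qquad a=b,\dots,m-1,
\label{qq}
\ee
in such a way that $g_{a,b}/y_a$ is a rational function of $\xi$ of degree at most $d_b-d_{a+1}$ at infinity, with at most simple poles, situated at the points $\xi(x_{aj})$.

The shifts of $x$ are affine substitutions in $\xi$, and $\xi^+-\xi^-=s(i)e^{2\ga x}$. So the operator $\partial f=e^{-2\ga x}(f^+-f^-)$ lowers the degree $d$ of a polynomial
in $\xi$ exactly by one, as long as $d>0$ and $d\ga<\pi$. Equation (\ref{qq}) reads
$$
\partial\Big(\frac{g_{a,b}}{y_a}\Big)=-e^{-2\ga x}\,\frac{y_{a+1}\,g_{a-1,b}}{y_a^+y_a^-}\,.
$$
The right hand side is rational in $\xi$, of degree at most $d_b-d_{a+1}-1$, and it has at most simple poles at $x=x_{aj}\pm i/2$. By the preceding equation (\ref{qq}), or
trivially if $a=b$, the function $g=g_{a-1,b}$ satisfies (\ref{res}). This means that the residues of $y_{a+1}g/(y_a^+y_a^-)$ at $x_{aj}\pm i/2$ are opposite. Therefore all the poles can be
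removed by subtracting a combination of the functions $\partial\big((\xi-\xi(x_{aj}))^{-1}\big)$. What remains is a polynomial, and it lies in the image of $\partial$ by (\ref{range}).
This solves (\ref{qq}).

Put $f_b=g_{m-1,b}$. It is a polynomial in $\xi$ of degree at most $d_b$. The Desnanot--Jacobi identity and (\ref{qq}) give, by descending induction on $a$,
$$
g_{a,b}=\Wr(f_m,\dots,f_{a+2},f_b),\qquad y_a=\Wr(f_m,\dots,f_{a+1}).
$$
In particular, the Wronskian of all the $f_b$ is $y_0$, which forces $\deg f_b=d_b$. By Lemma \ref{lem:eig} and (\ref{expand}), the number
\be
s(i)\,\frac{d}{dx}\log\frac{s(x)^n\Lambda_f(x)}{s(x+i)^n}\,\Big|_{x=0}
\label{logder}
\ee
is an eigenvalue of $\HH$. The three-term Pl\"ucker relation gives
$$
\Lambda_f=\frac{y_0^{++}\,y_1^-}{y_0\,y_1^+}+\frac{\mbox{an entire function}}{y_1^+}\,.
$$
So the fraction in (\ref{logder}) equals ${\rm const}\cdot y_1^-/y_1^++O(x^n)$. By (\ref{phase}), the number (\ref{logder}) is the energy (\ref{energy}).

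If $\ga=\pi/(m+1)$, the functions $f_b$ have the period $i(m+1)$. Then $\Wr^*(x)=\pm\Wr(x-i)$, so $s(x)^n\Lambda_f={\rm const}\cdot s(x-i)^n$. Thus (\ref{logder}) equals
$-2n\cos\ga$. \epf

In the rest of this section $n=mp$ and $\la=(p,\dots,p)$, so that $\mu=\nu=0$ and (\ref{range}) becomes $0\le\ga<\pi/m$. We call this module $S^\la$ the {\it vacuum sector}.

\begin{lemma}\label{lem:pf}
The vacuum sector can be realized in a basis where $U_1,\dots,U_n$ are non-negative matrices, continuous in $\ga$, and $-\HH=\sum_kU_k$ is an irreducible matrix.
Consequently, the eigenvalue $E_n=E_n(\ga)$ of $\HH$ with the least real part is real, simple and continuous in $\ga$.
\end{lemma}

\pf The elements $U_k$ obey the relations of the Kazhdan--Lusztig generators $C'_{s_k}$. We realize $S^\la$ as a left cell module \cite{KL}. For $k<n$, the operator $U_k$ either multiplies
a basis vector by $\de>0$ or sends it to a combination of basis vectors with non-negative integer coefficients independent of $\ga$. The resulting oriented graph is strongly
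connected, by the definition of a cell.

For $U_n$ we use an argument familiar from \cite{Rh}. In any left cell module the standard basis element of the Hecke algebra corresponding to the longest permutation acts as a
scalar times a permutation of the basis \cite{Ma}. As $\la$ is rectangular, the restriction of $S^\la$ to $H_{n-1}(q)$ is generically irreducible. So, with the same basis, it is a left cell
module of $H_{n-1}(q)$ \cite{BV}. Up to a sign, $G$ is the quotient of the two longest elements. Hence it is a scalar times a permutation matrix, and $U_n=G^{-1}U_{n-1}G$ is non-negative.
The last claim is the Perron--Frobenius theorem. \epf

Let $\ga=\pi/\ell$ with an integer $\ell>m$. Then $S^\la$ has a composition factor $D^\la$ constructed by Wenzl \cite{W} (see also \cite{GW}). Its orthonormal basis consists of the
standard tableaux all of whose intermediate diagrams $\la'$ satisfy $\la'_1-\la'_m\le\ell-m$. The $U_k$, $k<n$, act in it by the self-adjoint matrices of Young's orthogonal form.
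In particular, $U_k$ multiplies a tableau by $\de$ if $k$ and $k+1$ are in the same column.

\begin{lemma}\label{lem:wenzl}
For $\ga=\pi/\ell$ the number $E_n$ is an eigenvalue of $\HH$ in $D^\la$. For $\ell=m+1$ it equals $-n\de$.
\end{lemma}

\pf Split the sites into $p$ consecutive blocks of length $m$. For $\ga<\pi/m$ the algebra $H_m(q)$ is semisimple, and in its irreducible modules the $U_k$ are self-adjoint with
$0\le U_k\le\de$. Therefore the limit
$$
\Pi=\lim_{t\to+\infty}\exp\Big(t\sum_{m\nmid k}(U_k-\de)\Big)
$$
exists in $H_n(q)$ and is the product of the skew-symmetrizers of the blocks. By Lemma \ref{lem:pf} it is a non-negative matrix in $S^\la$. Its rank does not depend on $\ga$, and at $\ga=0$
it equals one by Young's rule.

The element $\Pi$ fixes the tableau filled column by column, which belongs to $D^\la$. So it kills all other composition factors, and
$\Tr_{D^\la}\Pi e^{-t\HH}=\Tr_{S^\la}\Pi e^{-t\HH}$. As $t\to+\infty$, the matrix $e^{t(E_n-\HH)}$ in $S^\la$ tends to a matrix with strictly positive entries. Hence our trace is
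asymptotic to a positive multiple of $e^{-tE_n}$, and $E_n$ occurs in $D^\la$. For $\ell=m+1$ the module $D^\la$ is spanned by the above tableau. All $U_k$ are conjugate to $U_1$,
so they act in it as $\de$. \epf

\begin{proposition}\label{prop:ground}
For every $n$ divisible by $m$ and every $0\le\ga<\pi/m$, the number $E_n$ is the energy of a regular solution.
\end{proposition}

\pf Choose $\ga_0<\pi/m$ exceeding both the given $\ga$ and $\pi/(m+1)$, and take the connected set of Lemma \ref{lem:exist}. The energy $E$ is continuous on it, and by Lemma \ref{lem:wr}
it is always an eigenvalue of $\HH$. The subset where $E=E_n(\ga)$ is closed. It is open, because $E_n(\ga)$ is a simple eigenvalue. By Lemmas \ref{lem:wr} and \ref{lem:wenzl} it contains
the points lying over $\pi/(m+1)$. So it is the whole set. \epf

\section{Finite-size corrections}

Now we fix $\ga$, $\mu$, $\nu$ subject to (\ref{range}), let $n$ tend to infinity, and take for each $\la$ an arbitrary regular solution. Introduce the functions
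$$
N_a(x)=\#\{j:\ x_{aj}\le x\}\quad(0\le a\le m),\qquad X_a=Z_a-N_a-\mu_a\quad(1\le a<m).
$$
The function $X_a$ is smooth between the roots of level $a$. By (\ref{bethe}) it jumps from $\frac12$ to $-\frac12$ at each of them. Its limits at $\pm\infty$ are the constants
(\ref{limits}). The equations for $X_a$ derived below are a real form of the nonlinear integral equations of \cite{KBP, DdV, Z}.

With the convention $\hat f(\omega)=\int f(x)e^{i\omega x}dx$ we have
$$
\hat k_r(\omega)=\frac{\sinh\frac{(1-rh)\omega}{2h}}{\sinh\frac{\omega}{2h}},\qquad 1+\hat k_2=2\cosh\frac\omega2\cdot\hat k_1 .
$$
Let $\sigma(x)=1/(2\cosh\pi x)$, so that $\hat\sigma=1/(2\cosh\frac\omega2)$. Let $b$ be the function $k_1$ with $\ga$ replaced by $\ga/(1-h)$, so that $\hat b=\hat k_2/\hat k_1$.
The convolution $\varrho=\sigma*b$ is positive and even, and
\be
\int\varrho\le\frac12,\qquad|\varrho'|\le\pi\varrho,\qquad(1-\hat\varrho)(1+\hat k_2)=1,\qquad(1-\hat\varrho)\hat k_1=\hat\sigma .
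\label{rho}
\ee
Put $Y_a=X_a-X_a^-=Z_a+h-N_a$. By the definition of $Z_a$,
$$
Y_a=k_1*(N_{a-1}+N_{a+1})-N_a-k_2*N_a .
$$
Subtracting from this identity its convolution with $\varrho$ we obtain
\be
Z_a+h=N_a+Y_a=\sigma*(N_{a-1}+N_{a+1})+\varrho*Y_a .
\label{rankone}
\ee

The next lemma is the key estimate. It uses nothing about the neighbouring levels except that $N_{a\pm1}$ are non-decreasing. For related estimates in rank one see \cite{DS, K}.

\begin{lemma}\label{lem:bound}
The functions $X_a$ are bounded uniformly in $n$.
\end{lemma}

\pf We omit the index $a$ and put $\|X\|=\sup|X|$, $w=\varrho*X$. We may assume that $\|X\|\ge1$. By (\ref{rho}), $|w|\le\|X\|/2$ and $|w'|\le\pi\|X\|/2$.
By (\ref{rankone}), the function $X-w$ is non-decreasing on each interval free of roots. So, if $x'\le x<x''$ are the roots nearest to $x$, then
\be
-\tfrac12+w(x)-w(x')\le X(x)\le\tfrac12+w(x)-w(x'').
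\label{two}
\ee
Each of these inequalities needs only the root which enters it. If this root does not exist, we compare $X-w$ with its limit at infinity and get instead
$X(x)\ge-\|X\|/2-|X^-|$ or $X(x)\le\|X\|/2+|X^+|$, respectively.

Let $x_0$ be a root. For $x_0\le x\le x_0+1/\pi$ we have $x_0\le x'\le x$, so (\ref{two}) and the bound for $w'$ give $X(x)\ge-(1+\|X\|)/2$. In the same way, $X(x)\le(1+\|X\|)/2$ for
$x_0-1/\pi\le x<x_0$. Put $\eta=\int_0^{1/\pi}\varrho>0$. Using these bounds in the integral for $w(x_0)$, and the bound $|X|\le\|X\|$ elsewhere, we find
$$
|w(x_0)|\le\Big(\frac12-\eta\Big)\|X\|+\eta\,\frac{1+\|X\|}{2}=\frac{\|X\|}{2}-\frac\eta2\,(\|X\|-1).
$$
Substitute this in (\ref{two}). Then either $\|X\|\le\|X\|/2+\max|X^\pm|$, or $\|X\|\le\frac12+\|X\|-\frac\eta2(\|X\|-1)$. Thus $\|X\|\le\max(2|X^+|,\,2|X^-|,\,1+1/\eta)$. \epf

We now solve (\ref{rankone}) for all levels together. Let $A$ be the adjacency matrix of the Dynkin diagram of $sl_m$. Its norm is less than $2$, while $\int\sigma=\frac12$.
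So the series
$$
S=\sigma+(\sigma*\sigma)A+(\sigma*\sigma*\sigma)A^2+\dots
$$
converges, together with its derivative, in $L^1$ with the weight $1+|x|$. The entries $\eps_a=S_{a1}=S_{1a}$ are
$$
\hat\eps_a=\frac{\sinh\frac{(m-a)\omega}{2}}{\sinh\frac{m\omega}{2}},\qquad
\eps_a(x)=\frac1m\,\frac{\sin\frac{\pi a}{m}}{\cosh\frac{2\pi x}{m}-\cos\frac{\pi a}{m}}\,.
$$
Put $K=S*b-SA$. This is an even function with values in symmetric matrices, and $\int(1+|x|)|K'(x)|\,dx<\infty$, since the same is true of $S$, $S'$ and $b'$. We have
\be
1-\hat K=(1-\hat\varrho)(1-\hat\sigma A)^{-1},\qquad\hat k_1(1-\hat K)=\hat S,\qquad1-\hat K(0)=\frac{(2-A)^{-1}}{1-h}\,.
\label{K}
\ee
In the vector notation, (\ref{rankone}) turns into $N=\eps*N_0-Y+K*Y$. The function $N_0$ is a step of height $n$ at the origin. Differentiating $Z+h=N+Y$ we get
\be
Z_a'=n\,\eps_a+(K'*X)_a .
\label{zprime}
\ee
Besides, $k_1*N_1=k_1*\eps_1*N_0-\sum_a\eps_a*Y_a$. The derivative of the left hand side at $0$ is the sum in (\ref{energy}). This gives the exact formula
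\be
E=n\,\EE-\frac{2\pi\sin\ga}{\ga}\sum_a\int\eps_a'X_a\,dx .
\label{exact}
\ee

\begin{lemma}\label{lem:weak}
As $n\to\infty$, we have $X_a\to0$ and $X_a^2\to\frac1{12}$ in the weak-$*$ topology of $L^\infty(\RR)$.
\end{lemma}

\pf By Lemma \ref{lem:bound} it is enough to work on a fixed bounded interval. By the same lemma and (\ref{zprime}), $X_a'=n\eps_a+O(1)$ between the roots. As $X_a$ is bounded, the gaps between
the roots in our interval are $O(1/n)$. In each gap $X_a$ increases from $-\frac12$ to $\frac12$, and its derivative is constant up to a factor $1+O(1/n)$. So the mean values of $X_a$ and
$X_a^2$ over a gap tend to $0$ and $\frac1{12}$ uniformly. \epf

We regard vectors of $\RR^{m-1}$ as weights of $sl_m$ written in the basis of fundamental weights. Thus $|\mu|^2=\mu^t(2-A)^{-1}\mu$. For $\rho=(1,\dots,1)$ we have
$|\rho|^2=m(m^2-1)/12$.

\begin{proposition}\label{prop:asymp}
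The energy of a regular solution satisfies
$$
E=n\,\EE+\frac{2\pi v_F}{n}\Big(\frac{|X^+|^2+|X^-|^2}{2(1-h)}-\frac{m-1}{12}\Big)+o(1/n).
$$
\end{proposition}

\pf Put $\chi_a=\eps_a'/\eps_a$ and $\alpha=2\pi/m$. The functions $\chi_a'$ and $\chi_a+\alpha\,{\rm sgn}\,x$ are integrable. By (\ref{zprime}),
$$
n\sum_a\int\eps_a'X_a=I_1-I_2,\qquad I_1=\sum_a\int\chi_aX_aZ_a',\qquad I_2=\sum_a\int\chi_aX_a\,(K'*X)_a .
$$
These integrals converge, since $Z_a'$ and $\eps_a$ are integrable.

The function $X_a^2$ is continuous, because $X_a$ jumps from $\frac12$ to $-\frac12$. Its derivative is $2X_aZ_a'$. Integrating by parts and applying Lemma \ref{lem:weak} we get
\begin{eqnarray*}
I_1&=&-\frac\alpha2\sum_a\big((X_a^+)^2+(X_a^-)^2\big)-\frac12\sum_a\int\chi_a'X_a^2\\
&=&-\frac\alpha2\sum_{a,\pm}(X_a^\pm)^2+\frac{\alpha(m-1)}{12}+o(1).
\end{eqnarray*}

Next, for a fixed $n$ the number $I_2$ is the limit as $t\to\infty$ of
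$$
\sum_{a,b}\int_{-t}^tdx\int_{-\infty}^\infty dy\ \chi_a(x)\,X_a(x)\,K'_{ab}(x-y)\,X_b(y).
$$
Consider first the region $y>t$. Shift both variables by $t$ and use dominated convergence, which applies as $\int|xK'(x)|\,dx<\infty$. The contribution of this region tends to
$$
-\alpha\sum_{a,b}X_a^+X_b^+\int_{x<0<y}K_{ab}'(x-y)\,dx\,dy=-\frac\alpha2\,(X^+)^t\hat K(0)X^+ .
$$
The region $y<-t$ gives the same expression with $X^-$. In the square $|x|,|y|<t$ we use the identity $K'_{ba}(y-x)=-K'_{ab}(x-y)$. It shows that the contribution of the square tends to
\be
\frac12\sum_{a,b}\iint\big(\chi_a(x)-\chi_b(y)\big)K'_{ab}(x-y)\,X_a(x)X_b(y)\,dx\,dy .
\label{double}
\ee
The kernel here belongs to $L^1(\RR^2)$, because $\int|\chi_a(y+u)-\chi_b(y)|\,dy\le{\rm const}\,(1+|u|)$. It does not depend on $n$. By Lemmas \ref{lem:bound} and \ref{lem:weak}, the
functions $X_a(x)X_b(y)$ are uniformly bounded and tend to zero weakly-$*$. Hence (\ref{double}) is $o(1)$ as $n\to\infty$.

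Altogether,
$$
I_1-I_2=\alpha\Big(\frac{m-1}{12}-\frac12\sum_\pm(X^\pm)^t\big(1-\hat K(0)\big)X^\pm\Big)+o(1).
$$
It remains to apply (\ref{K}) and (\ref{exact}). \epf

We can now formulate and prove our main result. The Kac table of the algebra $W_m$ with the central charge (\ref{const}) consists of the numbers \cite{FL}
$$
\Delta(\mu,\nu)=\frac{|\mu+\rho-(1-h)(\nu+\rho)|^2-h^2|\rho|^2}{2(1-h)}\,,
$$
where $\mu$ and $\nu$ are dominant integral weights.

\begin{theorem}\label{th:main}
Let $m\ge2$, $q=e^{i\ga}$, $0\le\ga<\pi/m$, and let $\EE$, $v_F$, $c$ be given by {\rm(\ref{const})}.

{\rm 1.} For $n$ divisible by $m$, the eigenvalue $E_n$ of $\HH$ with the least real part in the vacuum sector is real and simple in this sector. It is the energy of a real solution of the Bethe
equations {\rm(\ref{bethe})}, and
$$
E_n=n\,\EE-\frac{\pi v_F\,c}{6n}+o(1/n).
$$

{\rm 2.} Fix integers $0\le\mu_a\le\nu_a$ such that $\ga\,(\nu_1+\dots+\nu_{m-1}+m)<\pi$. Let $\la$ run over the partitions with $m$ rows and $\la_a-\la_{a+1}=\nu_a$.
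Then $\HH$ has in $S^\la$ a real eigenvalue of the form
$$
n\,\EE+\frac{2\pi v_F}{n}\Big(\Delta(\mu,\nu)+\Delta(\mu,0)-\frac{c}{12}\Big)+o(1/n).
$$
In particular, both statements hold for the chain {\rm(\ref{ham})} built from any skew-invertible involutive or Hecke symmetry of bi-rank $(m|0)$ with this value of $q$.
\end{theorem}

\pf By Lemmas \ref{lem:exist} and \ref{lem:wr}, a regular solution exists and its energy is an eigenvalue of $\HH$ in $S^\la$. By (\ref{limits}),
$$
X^+=(1-h)(\nu+\rho)-(\mu+\rho),\qquad X^-=(1-h)\rho-(\mu+\rho).
$$
Since $c=m-1-12h^2|\rho|^2/(1-h)$, Proposition \ref{prop:asymp} gives part 2. Part 1 follows from the case $\mu=\nu=0$, Lemma \ref{lem:pf} and Proposition \ref{prop:ground}. \epf

\section{Sutherland and anyon chains}

Here we apply Theorem \ref{th:main} to two families of self-adjoint Hamiltonians. We begin with involutive symmetries. For them $R_n$ in (\ref{ham}) represents the transposition of the first
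and the last site. Let $\psi$ be the logarithmic derivative of the gamma function.

\begin{corollary}
Let $R$ be a skew-invertible involutive symmetry of bi-rank $(m|0)$, for instance the flip in $\C^m\otimes\C^m$. For $n$ divisible by $m$, the least eigenvalue of $R_1+\dots+R_n$ on the
whole space $V^{\otimes n}$ is
$$
n\Big(1-\frac2m\big(\psi(1)-\psi(1/m)\big)\Big)-\frac{\pi^2(m-1)}{3mn}+o(1/n).
$$
\end{corollary}

\pf For $\ga=0$ we have $v_F=2\pi/m$, $c=m-1$ and
$$
\EE=-2\int_0^\infty\frac{e^{-\omega}-e^{-m\omega}}{1-e^{-m\omega}}\,d\omega=-\frac2m\big(\psi(1)-\psi(1/m)\big).
$$
So we only have to show that the least eigenvalue of $\HH$ occurs in the vacuum sector. The spectrum depends on $R$ only through $m$, and we take $R=P$, $V=\C^m$. Let $n=mp$.
Every $S^\la$ with at most $m$ rows occurs in the subspace of weight $(p,\dots,p)$. Multiply each basis vector $v_{a_1}\otimes\dots\otimes v_{a_n}$ of this subspace by $-1$ raised to the number of
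inversions in the word $a_1\dots a_n$. Then the operators $U_k=1-P_k$, $k<n$, become non-negative matrices. So does $U_n$, because the cyclic shift becomes a permutation matrix times
$(-1)^{n-p}$. The matrix $-\HH$ is irreducible, so the ground state is unique and has positive coordinates.

The tensor product of $p$ copies of the determinant vector in $(\C^m)^{\otimes m}$ is $SL_m$-invariant. Up to a common sign its coordinates are non-negative. Thus, the ground state is not
orthogonal to the $SL_m$-invariants, which form the vacuum sector. Being unique, it lies in this sector. \epf

For $m=2$ this is the expansion $n(1-2\log2)-\pi^2/(6n)+o(1/n)$ for the Heisenberg chain. In part 2 of the theorem the weights at $\ga=0$ become $|\nu-\mu|^2/2$ and $|\mu|^2/2$. These are
the weights of vertex operators in the Wess--Zumino--Witten model $SU(m)_1$.

Now let $\ga=\pi/\ell$ with an integer $\ell>m$, and let $\la$ be rectangular. Wenzl's module $D^\la$ is the space of states of $n$ fundamental anyons of the theory $SU(m)_{\ell-m}$ with trivial
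total charge. The operator $U_k/\de$ projects two neighbours onto the skew-symmetric fusion channel. Its matrix elements are those entering the critical face models of Jimbo, Miwa and Okado \cite{JMO}.
The operators $R_k$ are unitary in $D^\la$. Hence $\HH$ is self-adjoint there, and it describes anyons placed along a ring.

\begin{corollary}
The ground state of the anyon chain $(D^\la,\HH)$ is unique. Its energy is given by {\rm(\ref{main})} with $\ga=\pi/\ell$ and
$$
c=(m-1)\Big(1-\frac{m(m+1)}{\ell(\ell-1)}\Big).
$$
\end{corollary}

\pf The spectrum in $D^\la$, counted with multiplicities, is a part of the spectrum in $S^\la$. It contains $E_n$ by Lemma \ref{lem:wenzl}. Now apply part 1 of Theorem \ref{th:main}. \epf

So the central charges of all unitary minimal models of $W_m$ are obtained. For $m=2$ these are the unitary Virasoro models, and $\ell=5$ gives the value $c=7/10$ for the golden chain of \cite{F}.

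\begin{remark}\rm
Theorem \ref{th:main} does not describe the whole low-lying spectrum, since solutions with complex roots are not considered. For $\ga>0$ we do not claim that $E_n$ is also minimal among the
other sectors. Nor do we treat real $q\ne1$, for which the chain is expected to be massive.
\end{remark}

\begin{thebibliography}{DKKMT}

\bibitem[A]{A} I. Affleck, Universal term in the free energy at a critical point and the conformal anomaly, Phys. Rev. Lett. 56 (1986), 746--748.

\bibitem[BVV]{BVV} O. Babelon, H. J. de Vega, C.-M. Viallet, Exact solution of the $Z_{n+1}\times Z_{n+1}$ symmetric generalization of the XXZ model, Nucl. Phys. B 200 (1982), 266--280.

\bibitem[BV]{BV} D. Barbasch, D. Vogan, Primitive ideals and orbital integrals in complex exceptional groups, J. Algebra 80 (1983), 350--382.

\bibitem[BR]{BR} V. Bazhanov, N. Reshetikhin, Restricted solid-on-solid models connected with simply laced algebras and conformal field theory, J. Phys. A 23 (1990), 1477--1492.

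\bibitem[BCN]{BCN} H. Bl\"ote, J. Cardy, M. Nightingale, Conformal invariance, the central charge, and universal finite-size amplitudes at criticality, Phys. Rev. Lett. 56 (1986), 742--745.

\bibitem[B]{B} F. Browder, On continuity of fixed points under deformations of continuous mappings, Summa Brasil. Math. 4 (1960), 183--191.

\bibitem[DdV]{DdV} C. Destri, H. J. de Vega, Unified approach to thermodynamic Bethe ansatz and finite size corrections for lattice models and field theories, Nucl. Phys. B 438 (1995), 413--454.

\bibitem[dV]{dV} H. J. de Vega, Finite-size corrections for nested Bethe ansatz models and conformal invariance, J. Phys. A 20 (1987), 6023--6036.

\bibitem[DZ]{DZ} P. Di Francesco, P. Zinn-Justin, The quantum Knizhnik--Zamolodchikov equation, generalized Razumov--Stroganov sum rules and extended Joseph polynomials, J. Phys. A 38 (2005), L815--L822.

\bibitem[DS]{DS} T. Dorlas, M. Samsonov, On the thermodynamic limit of the 6-vertex model, arXiv:0903.2657.

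\bibitem[DKKMT]{DKKMT} H. Duminil-Copin, K. Kozlowski, D. Krachun, I. Manolescu, T. Tikhonovskaia, On the six-vertex model's free energy, Comm. Math. Phys. 395 (2022), 1383--1430.

\bibitem[FL]{FL} V. Fateev, S. Lukyanov, The models of two-dimensional conformal quantum field theory with $Z_n$ symmetry, Internat. J. Modern Phys. A 3 (1988), 507--520.

\bibitem[F]{F} A. Feiguin, S. Trebst, A. Ludwig, M. Troyer, A. Kitaev, Z. Wang, M. Freedman, Interacting anyons in topological quantum liquids: the golden chain, Phys. Rev. Lett. 98 (2007), 160409.

\bibitem[GW]{GW} F. Goodman, H. Wenzl, Littlewood--Richardson coefficients for Hecke algebras at roots of unity, Adv. Math. 82 (1990), 244--265.

\bibitem[GPS]{GPS} D. Gurevich, P. Pyatov, P. Saponov, Representation theory of (modified) Reflection Equation Algebra of $GL(m|n)$ type, arXiv:math/0612815.

\bibitem[GS]{GS} D. Gurevich, P. Saponov, Braided Yangians, arXiv:1612.05929.

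\bibitem[GSS]{GSS} D. Gurevich, P. Saponov, A. Slinkin, Bethe subalgebras in braided Yangians and Gaudin-type models, arXiv:1810.03126.

\bibitem[JMO]{JMO} M. Jimbo, T. Miwa, M. Okado, Solvable lattice models whose states are dominant integral weights of $A^{(1)}_{n-1}$, Lett. Math. Phys. 14 (1987), 123--131.

\bibitem[KZ]{KZ} M. Karowski, A. Zapletal, Quantum-group-invariant integrable $n$-state vertex models with periodic boundary conditions, Nucl. Phys. B 419 (1994), 567--588.

\bibitem[KL]{KL} D. Kazhdan, G. Lusztig, Representations of Coxeter groups and Hecke algebras, Invent. Math. 53 (1979), 165--184; Schubert varieties and Poincar\'e duality, Proc. Sympos. Pure Math. 36 (1980), 185--203.

\bibitem[KBP]{KBP} A. Kl\"umper, M. Batchelor, P. Pearce, Central charges of the 6- and 19-vertex models with twisted boundary conditions, J. Phys. A 24 (1991), 3111--3133.

\bibitem[K]{K} K. Kozlowski, On condensation properties of Bethe roots associated with the XXZ chain, Comm. Math. Phys. 357 (2018), 1009--1069.

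\bibitem[KR]{KR} P. Kulish, N. Reshetikhin, Diagonalisation of $GL(N)$ invariant transfer matrices and quantum $N$-wave system (Lee model), J. Phys. A 16 (1983), L591--L596.

\bibitem[Ma]{Ma} A. Mathas, On the left cell representations of Iwahori--Hecke algebras of finite Coxeter groups, J. London Math. Soc. 54 (1996), 475--488.

\bibitem[MTV]{MTV} E. Mukhin, V. Tarasov, A. Varchenko, Spaces of quasi-exponentials and representations of the Yangian $Y(gl_N)$, Transform. Groups 19 (2014), 861--885.

\bibitem[MV]{MV} E. Mukhin, A. Varchenko, Solutions to the XXX type Bethe ansatz equations and flag varieties, Cent. Eur. J. Math. 1 (2003), 238--271.

\bibitem[Rh]{Rh} B. Rhoades, Cyclic sieving, promotion, and representation theory, J. Combin. Theory Ser. A 117 (2010), 38--76.

\bibitem[RTV]{RTV} R. Rim\'anyi, V. Tarasov, A. Varchenko, Trigonometric weight functions as K-theoretic stable envelope maps for the cotangent bundle of a flag variety, J. Geom. Phys. 94 (2015), 81--119.

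\bibitem[St]{St} Yu. Stroganov, The importance of being odd, J. Phys. A 34 (2001), L179--L185.

\bibitem[Su]{Su} B. Sutherland, Model for a multicomponent quantum system, Phys. Rev. B 12 (1975), 3795--3805.

\bibitem[W]{W} H. Wenzl, Hecke algebras of type $A_n$ and subfactors, Invent. Math. 92 (1988), 349--383.

\bibitem[YY]{YY} C. N. Yang, C. P. Yang, One-dimensional chain of anisotropic spin-spin interactions I, II, Phys. Rev. 150 (1966), 321--339.

\bibitem[Z]{Z} P. Zinn-Justin, Nonlinear integral equations for complex affine Toda models associated with simply laced Lie algebras, J. Phys. A 31 (1998), 6747--6770.

\end{thebibliography}

\end{document}
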